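\documentclass[10pt,letterpaper]{article}
\usepackage{amsthm,amsmath,amssymb,enumerate,hyperref}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem*{main}{Main Lemma}
\newtheorem*{key}{Key Lemma}
\newtheorem*{nonvan}{Non-vanishing Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Per}{\mathcal{P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Non-integrability of the double pendulum\\ for all masses and lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
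\maketitle

\begin{abstract}
We study the planar double pendulum, allowing its links to be arbitrary rigid bodies and its potential to be any real trigonometric polynomial. The system is integrable when the links are uncoupled, and when the potential depends only on the angle between them.

We prove that there are no other integrable cases. In every other case, each sufficiently high energy level carries no non-constant real-analytic or real-meromorphic first integral, and no smooth integral of Bott type. In particular, the classical double pendulum has no analytic first integral independent of the energy, whatever its masses and lengths. The obstruction is the first variation of the holonomy of a leaf at infinite energy along a commutator of two loops.

The earlier proofs of non-integrability known to us require either a small parameter in the pendulum or inequalities on its parameters. No such restriction is needed here.
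\end{abstract}

\tableofcontents

\section{Introduction}

The position of a planar double pendulum is given by two angles $\theta_1,\theta_2\in\R/2\pi\Z$. We write $\varphi=\theta_2-\theta_1$ for the angle between the links. The energy is
\begin{equation}\label{eq:H}
H=T+V(\theta_1,\theta_2),\qquad T=\tfrac12A\dot\theta_1^2+C\cos\varphi\;\dot\theta_1\dot\theta_2+\tfrac12B\dot\theta_2^2 .
\end{equation}
Unless we say otherwise, $V$ is a real trigonometric polynomial and
\begin{equation}\label{eq:ABC}
A>0,\qquad B>0,\qquad 0<C<\sqrt{AB}.
\end{equation}
The last condition says that the links are coupled and that $T$ is positive definite.

\begin{remark}\label{rmk:classical}
The \emph{classical} double pendulum consists of point masses $m_1,m_2$ on weightless rods of lengths $l_1,l_2$, in a uniform field $g$. It has
\[ A=(m_1+m_2)l_1^2,\qquad B=m_2l_2^2,\qquad C=m_2l_1l_2,\]
\[ V=-(m_1+m_2)gl_1\cos\theta_1-m_2gl_2\cos\theta_2 .\]
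Condition (\ref{eq:ABC}) holds for all positive masses and lengths.
\end{remark}

\begin{definition}
A function on a connected real-analytic manifold is \emph{meromorphic} if it is locally a quotient of real-analytic functions, which may take complex values. A $C^\infty$ function is \emph{flat} at a point if its Taylor series there is constant.
\end{definition}

Real-analytic functions are meromorphic in this sense. So are the restrictions to the real phase space of meromorphic functions on its complexification. A Morse--Bott function is nowhere flat.

\subsection{Integrability of the double pendulum}

The double pendulum is the standard example of a chaotic mechanical system, yet its non-integrability has been proved only for some values of the parameters.

Burov \cite{Bur86} and Dullin \cite{Dul94} used the splitting of separatrices for pendulums close to integrable ones. Moauro and Negrini \cite{MN98} and Ivanov \cite{Iva01} found chaotic trajectories when the ratio of the masses is small. Bolotin and Negrini \cite{BN97} gave a variational criterion, which applies at energies near the maximum of $V$ and in a certain region of parameters. Where they apply, these methods also describe the chaotic motions.

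For several other classical systems, all values of the parameters have been treated by the method of Ziglin \cite{Zig82,Zig97} or by differential Galois theory \cite{Mor99}. Both start from an explicit non-stationary solution, and none is available for the double pendulum under gravity. Stachowiak and Szumi\'nski \cite{SS15} discuss this obstacle and treat constrained variants of the system in which it disappears. To our knowledge, the problem for arbitrary masses and lengths has remained open, even for integrals that are meromorphic on the whole complex phase space.

In this work we solve it on the real phase space. The main idea comes from the theory of holomorphic foliations. Ram\'irez \cite{Ram14}, building on work of Pyartli \cite{Pya00}, showed that a generic quadratic vector field on $\C^2$ is determined by the holonomy of its leaf at infinity. He computes this holonomy along commutators from the variational equations, and obtains integrals of multivalued forms whose vanishing is a strong restriction on the lower order terms of the field. In our problem the lower order term is the potential, and the leaves at infinity are the complex orbits of the pendulum without forces. These orbits are explicit.

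\subsection{Statement of the theorem}

\begin{theorem}\label{thm:main}
Assume \textnormal{(\ref{eq:ABC})}, and let $V$ be a real trigonometric polynomial which is not a function of $\theta_2-\theta_1$ alone. There exists $E_0$ such that for every $E>E_0$ the following hold.
\begin{enumerate}[\upshape(a)]
\item Every meromorphic first integral on the level $\{H=E\}$ is constant.
\item The level $\{H=E\}$ contains a hyperbolic periodic orbit along which every $C^\infty$ first integral on that level is flat.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:classical}
For all $m_1,m_2,l_1,l_2,g>0$, the classical double pendulum has no meromorphic first integral independent of $H$. In particular it has no real-analytic one.
\end{corollary}

A \emph{compound} double pendulum consists of two rigid bodies with positive moments of inertia about their axes. The first turns about a fixed horizontal axis. The second turns about a parallel hinge, fixed in the first body at distance $l$ from that axis. Let $s$ be the distance from the hinge to the centre of mass of the second body.

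\begin{corollary}\label{cor:compound}
A compound double pendulum in a uniform field $g$ has a meromorphic first integral independent of $H$ if and only if $g\,l\,s=0$.
\end{corollary}

For a general potential, the notions of integrability considered above all coincide.

\begin{corollary}\label{cor:equiv}
Assume \textnormal{(\ref{eq:ABC})} and let $V$ be a real trigonometric polynomial. The following are equivalent.
\begin{enumerate}
\item $V$ is a function of $\theta_2-\theta_1$.
\item There is a real-analytic first integral independent of $H$.
\item There is a meromorphic first integral independent of $H$.
\item Arbitrarily high energy levels carry non-constant meromorphic first integrals.
\item Arbitrarily high energy levels carry nowhere flat $C^\infty$ first integrals.
\end{enumerate}
\end{corollary}

\subsection{On the assumptions}

No genericity assumption is made, and the hypotheses of Theorem \ref{thm:main} cannot simply be dropped. If $C=0$, every potential $V_1(\theta_1)+V_2(\theta_2)$ is integrable. It also matters that $V$ is a polynomial. Indeed, if $A=B$, the real-analytic potential
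\[ V=\frac{\cos(\theta_1+\theta_2)}{A+B+2C\cos\varphi} \]
has the first integral $\frac12L^2+\cos(\theta_1+\theta_2)$, where $L$ is the angular momentum.

Theorem \ref{thm:main} concerns first integrals. We do not prove that the topological entropy is positive for all values of the parameters, and we say nothing about individual levels of low energy.

\section{Structure of the work}

\subsection{Ideas behind the proof of Theorem \ref{thm:main}}

After rescaling the velocities, the motion at energy $E$ becomes a vector field $X_\eps$ on a fixed three-manifold $M$, where $\eps=1/(2E)$. The field $X_0$ describes the motion at infinite energy. It is the geodesic flow of $T$, and it preserves the angular momentum $L$.

The field $X_0$ has a hyperbolic periodic orbit $\Pi$, in which the links are folded onto each other and rotate together. Two homoclinic cylinders are attached to it, one for each direction in which the links can unfold. For small $\eps$ the orbit persists as $\Pi_\eps$, and near it $X_\eps$ has an analytic first integral $J_\eps$. Carrying $J_\eps$ forwards and backwards along a homoclinic cylinder, we get two first integrals $J^u_\eps$ and $J^s_\eps$ near the middle of the cylinder. We call the two regions where this is done $W_+$ and $W_-$. A global first integral forces
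\begin{equation}\label{eq:dep}
dJ^u_\eps\wedge dJ^s_\eps\equiv0\quad\text{on }W_+\text{ and on }W_- .
\end{equation}

The Poincar\'e--Melnikov method compares $J^u_\eps$ and $J^s_\eps$ on the separatrix. It leads to a number which we cannot show to be non-zero for all pendulums. Condition (\ref{eq:dep}), however, also involves the neighbouring values of $L$. To first order in $\eps$ it says that an integral
\[ \Per_m(\mu)=\int_{[\gamma_+,\ \ell\gamma_-\ell^{-1}]}\omega_m,\qquad \mu=L^2, \]
vanishes identically in $\mu$. Here $\omega_m$ is a multivalued form built from the $m$th harmonic of $V$, the $\gamma_\pm$ are the two real loops of the unperturbed motion, and $\ell$ is a complex path joining them. Precise definitions are given in Sections \ref{sec:def} and \ref{sec:local}.

Up to a factor, $\Per_m$ is the $m$th harmonic of the first variation in $\eps$ of the holonomy of $L$ along the commutator. As in \cite{Ram14}, the commutator eliminates an unknown coefficient, which here is the first order term of $J_\eps$. It then suffices to check that the resulting condition fails somewhere. We do this near $\mu=\infty$, where $\Per_m$ is governed by an Euler integral.

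Two further ideas are borrowed. The use of a normal form to compare first integrals along a homoclinic orbit goes back to Cushman \cite{Cus78}; see also \cite{Koz96}. That a real-analytic integral can be constrained by complex loops near a real saddle was observed by Ziglin \cite{Zig97}.

\subsection{Three fundamental lemmas}

Put $\theta=\theta_1$ and expand the potential as
\begin{equation}\label{eq:harm}
V=\sum_{m\in\Z}v_m(\varphi)\,e^{im\theta}.
\end{equation}
Each $v_m$ is a Laurent polynomial in $e^{i\varphi}$. If $v_m\neq0$, let $d_m$ be the highest exponent occurring in it.

\begin{main}
Let $\eps>0$ be small enough. Suppose $X_\eps$ has a non-constant meromorphic first integral, or a $C^\infty$ first integral which is not flat along $\Pi_\eps$. Then \textnormal{(\ref{eq:dep})} holds.
\end{main}

\begin{key}
If \textnormal{(\ref{eq:dep})} holds for a sequence of non-zero values of $\eps$ tending to $0$, then $\Per_m\equiv0$ for every $m\geq1$.
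\end{key}

\begin{nonvan}
If $m\geq1$, $v_m\neq0$ and $d_m\geq m/2$, then $\Per_m\not\equiv0$.
\end{nonvan}

\subsection{Two auxiliary results}

The only substantial result that we quote is the convergence of the normal form at a hyperbolic fixed point.

\begin{theorem}[Moser \cite{Mos56}; see also {\cite[\S23]{SM71}}]\label{thm:moser}
Let $P_\eps$ be a real-analytic family of area-preserving maps of the plane, and suppose $P_0$ has a hyperbolic fixed point with positive multipliers. On a neighbourhood of this point which is independent of small $\eps$, there are coordinates $(\xi,\eta)$, jointly analytic in the point and in $\eps$, such that
\begin{equation}\label{eq:moser}
P_\eps(\xi,\eta)=\big(\Lambda\xi,\ \Lambda^{-1}\eta\big),\qquad \Lambda=\Lambda(\xi\eta,\eps)>1 .
\end{equation}
\end{theorem}

The analytic dependence on $\eps$ comes from the usual proof. The coefficients of the normalizing series are holomorphic in $\eps$, and their majorant depends only on a bound for the map and on the distance from its multipliers to the unit circle.

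The second result is elementary. It takes the place of the lemma of Pyartli used in \cite{Ram14}.

\begin{lemma}\label{lem:euler}
Let $m\geq1$ and $d\geq m/2$ be integers, and let $\zeta(y)=(y-i)^{d-m}(y+i)^d$.
\begin{enumerate}[\upshape(i)]
\item If $d\geq m$, then $\int_{-i}^{i}\zeta\,dy\neq0$.
\item If $d<m$, then $\oint_{|y|=2}\zeta\,dy\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (i), the substitution $y=ix$ gives a non-zero multiple of $\int_{-1}^1(1-x)^{d-m}(1+x)^d\,dx>0$. In case (ii), the only pole is $y=i$, with residue $\binom{d}{m-d-1}(2i)^{2d-m+1}$. This is not zero because $0\leq m-d-1\leq d$.
\end{proof}

\section{Sketch of the proofs}

\subsection{The three lemmas: the strategy}

The Main Lemma holds because near $\Pi_\eps$ every first integral is a function of $J_\eps$. For the Key Lemma, we note that the first order term of $J_\eps$ provides a primitive of $\omega_m$ near the saddle. Condition (\ref{eq:dep}) extends this primitive around both real loops, so the integral along the commutator is zero.

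For the Non-vanishing Lemma we let $\mu\to\infty$. The real loops then stay in a bounded region, while the path $\ell$ becomes long, and along most of it $\omega_m$ is asymptotic to a multiple of $\zeta\,dy$. In case (i) of Lemma \ref{lem:euler}, the contribution of $\ell$ is too large to be cancelled by the real loops. This case already covers uniform gravity. In case (ii) we let $\mu$ turn around infinity and find that a non-zero residue would have to vanish.

\subsection{Deducing Theorem \ref{thm:main} from the lemmas}

Since $V$ is real and is not a function of $\varphi$, we have $v_m\neq0$ for some $m\geq1$. The $m$th harmonic is a combination of monomials $e^{i(n_1\theta_1+n_2\theta_2)}$ with $n_1+n_2=m$, and $d_m$ is the largest $n_2$ that occurs. Exchanging $\theta_1$ with $\theta_2$ and $A$ with $B$ preserves the form of (\ref{eq:H}). We may therefore assume $d_m\geq m/2$.

By the Non-vanishing Lemma and the Key Lemma, (\ref{eq:dep}) fails for all sufficiently small $\eps>0$. The Main Lemma now gives (a), and it gives (b) for the orbit $\Pi_\eps$. \qed

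\subsection{Deducing the corollaries}

We begin with Corollary \ref{cor:equiv}. If (1) holds, then $L$ is an analytic first integral. It is non-constant on each high energy level, and these levels are connected. So (1) implies (2), (4) and (5). Clearly (2) implies (3).

Suppose $F$ is as in (3). There are points of arbitrarily large energy at which $F$ is analytic and $dF\wedge dH\neq0$. The order of the pole of $F$ along the connected level through such a point is constant, hence zero. So $F$ restricts to a non-constant meromorphic function on that level, and (4) holds. Finally, each of (4) and (5) implies (1) by Theorem \ref{thm:main}.

Corollary \ref{cor:classical} follows by Remark \ref{rmk:classical}.

For Corollary \ref{cor:compound}, let $\theta_1$ be the direction from the fixed axis to the hinge, and $\theta_2$ the direction from the hinge to the centre of mass of the second body. Let $m_2$ be the mass of that body, and let $\mathcal I_1,\mathcal I_2$ be the moments of inertia of the bodies about their axes. Then
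\[ A=\mathcal I_1+m_2l^2,\qquad B=\mathcal I_2\geq m_2s^2,\qquad C=m_2ls,\qquad V=V_1(\theta_1)-m_2gs\cos\theta_2, \]
where $V_1$ is a first harmonic. If $gls\neq0$, then (\ref{eq:ABC}) holds and $V$ is not a function of $\varphi$. If $g=0$, then $L$ is conserved. If $ls=0$, the system splits into two independent ones. \qed

\section{Definitions and normalizations}\label{sec:def}

\subsection{The level of infinite energy}

Put $\eps=1/(2E)$ and divide the velocities by $\sqrt{2E}$. The motion on $\{H=E\}$ becomes the motion with energy $T+\eps V$ on the level $\{T+\eps V=\frac12\}$. For small $|\eps|$, dividing the velocities by $\sqrt{1-2\eps V}$ identifies this level with the three-torus $M=\{T=\frac12\}$. We obtain an analytic family of vector fields $X_\eps$ on $M$, with flows $\Phi^t_\eps$.

In the coordinates $(\theta,\varphi)$ set
\[ u=\dot\varphi,\qquad I=A+B+2C\cos\varphi,\qquad D=AB-C^2\cos^2\varphi . \]
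Both $I$ and $D$ are positive for real $\varphi$. The angular momentum is the momentum conjugate to $\theta$, and a direct computation gives
\begin{equation}\label{eq:L}
L=I\dot\theta+(B+C\cos\varphi)\,u,\qquad 2T=\frac{L^2+Du^2}{I}.
\end{equation}
Let $L_\eps$ be the function on $M$ which corresponds to the angular momentum on the level $\{T+\eps V=\frac12\}$. It is analytic in $\eps$, and
\begin{equation}\label{eq:Ldot}
L_0=L,\qquad X_\eps L_\eps=-\eps\,\partial_\theta V .
\end{equation}

The field $X_0$ commutes with the rotation $\partial_\theta$, so it descends to the surface $\Sigma=\{L^2+Du^2=I\}$. Thus $M=\Sigma\times S^1$. We only use the part of $\Sigma$ where $L>0$, on which $(\varphi,u)$ are coordinates. Put
\[ I_*=I(\pi)=A+B-2C,\qquad j_*=\sqrt{I_*}. \]
Near the point $O=(\pi,0)$ we have
\[ L^2=I_*+C(\varphi-\pi)^2-D(\pi)u^2+\dots,\qquad \dot u=\frac{C}{D(\pi)}(\varphi-\pi)+\dots \]
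So $O$ is a non-degenerate critical point of $L$ and a saddle of the reduced flow. At $O$ we have $\dot\theta=1/j_*>0$. Hence $\Pi=\{O\}\times S^1$ is a hyperbolic periodic orbit of $X_0$ with positive multipliers.

For $0<j\leq j_*$, the curve $\{L=j\}$ in $\Sigma$ consists of the two graphs
\begin{equation}\label{eq:graphs}
u=\pm\sqrt{(I-j^2)/D}.
\end{equation}
They are disjoint circles when $j<j_*$, and they are the two homoclinic loops of $O$ when $j=j_*$.

\subsection{The leaves at infinity and their loops}

On $\{L=j\}$ put $\mu=j^2$ and $y=\sqrt D\,u/j$. Then the reduced orbits lie on the complex curve
\[ \mathcal C_\mu=\big\{(\varphi,y)\in(\C/2\pi\Z)\times\C\ :\ I(\varphi)=\mu(1+y^2)\big\}. \]
Along them, by (\ref{eq:L}),
\begin{equation}\label{eq:forms}
j\,dt=\frac{\sqrt D\,d\varphi}{y},\qquad d\theta=\Big(\frac{\sqrt D}{y}-B-C\cos\varphi\Big)\frac{d\varphi}{I}.
\end{equation}
We always use the branch of $\sqrt D$ that is positive for real $\varphi$, continued along the path under consideration. If $\mu\neq0,I(0),I_*$, the curve is smooth and $d\varphi/y$ is holomorphic on it. The forms (\ref{eq:forms}) are then singular only at the zeros of $I$ and $D$. There $I$ takes one of the values
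\begin{equation}\label{eq:singular}
0,\qquad(\sqrt A-\sqrt B)^2,\qquad(\sqrt A+\sqrt B)^2 .
\end{equation}
These are real, and by (\ref{eq:ABC}) they lie outside the interval $[I_*,I(0)]$.

Fix $\delta>0$ so small that $[I_*-\delta,I_*]$ contains none of the values (\ref{eq:singular}) and $I_*-\delta>0$. Let
\[ \mathcal D=\{\Im\mu>0\}\cup(I_*-\delta,I_*). \]
The map $\varphi\mapsto I$ is a homeomorphism from the half-strip $S=\{0\leq\Re\varphi\leq\pi,\ \Im\varphi\leq0\}$ onto the closed upper half-plane. It is conformal in the interior.

\begin{definition}\label{def:loops}
Let $\mu\in\mathcal D$. We denote by $\gamma_\pm$ the loops on $\mathcal C_\mu$ given by
\[ y=\pm\sqrt{I(\varphi)/\mu-1},\qquad \pi\leq\varphi\leq3\pi, \]
with the principal branch of the square root. Their base points are $(\pi,\pm y_*)$, where $y_*=\sqrt{I_*/\mu-1}$. We denote by $\ell$ the path on $\mathcal C_\mu$ along which $y$ runs through the segment from $y_*$ to $-y_*$ and $\varphi\in S$.
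\end{definition}

Along $\ell$, the value of $I$ runs through the segment from $I_*$ to $\mu$ and back. Thus $\ell$ avoids the values (\ref{eq:singular}) and joins the base point of $\gamma_+$ to that of $\gamma_-$. For real $\mu$ the loops $\gamma_\pm$ are the circles (\ref{eq:graphs}).

\begin{definition}\label{def:period}
Put
\[ \omega_m=e^{im\theta}\,v_m(\varphi)\,\frac{\sqrt D\,d\varphi}{y}, \]
where $\theta$ is obtained by integrating (\ref{eq:forms}) along the path of integration. Unless stated otherwise, $\theta=0$ at the initial point. We define $\Per_m(\mu)$ as the integral of $\omega_m$ along the commutator $\gamma_+\gamma'\gamma_+^{-1}\gamma'^{-1}$, where $\gamma'=\ell\gamma_-\ell^{-1}$ and paths are read from left to right.
\end{definition}

The paths move continuously with $\mu$, their end points stay over $\varphi=\pi$, and they avoid all singularities. Hence $\Per_m$ is holomorphic in a neighbourhood of $\mathcal D$. Let $\tau_+,\tau_-,\tau_\ell$ be the values of $\exp\big(im\int d\theta\big)$ along $\gamma_+,\gamma_-,\ell$. Splitting the commutator into its pieces gives
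\begin{equation}\label{eq:split}
\Per_m=(1-\tau_-)\int_{\gamma_+}\omega_m+(\tau_+-1)\Big((1-\tau_-)\int_\ell\omega_m+\tau_\ell\int_{\gamma_-}\omega_m\Big).
\end{equation}

We shall also use the linear equation
\begin{equation}\label{eq:lin}
dG+im\,G\,d\theta=v_m\,\frac{\sqrt D\,d\varphi}{y}
\end{equation}
on $\mathcal C_\mu$. It is equivalent to $d(e^{im\theta}G)=\omega_m$. Continuation of its solutions along a path is an affine map of their values.

\section{Analysis of the local first integral}\label{sec:local}

\subsection{Construction of $J_\eps$}

Near $\Pi$ we have $\dot\theta>0$, so $X_\eps$ has a return map $P_\eps$ to the section $\{\theta=0\}$. The angle $\varphi$ and its conjugate momentum are coordinates on this section, and in them $P_\eps$ preserves area. Theorem \ref{thm:moser} applies. Let $\Pi_\eps$ be the periodic orbit through the fixed point of $P_\eps$.

\begin{proposition}\label{prop:local}
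Fix a small $\eps$, and let $P=P_\eps$ be as in \textnormal{(\ref{eq:moser})}.
\begin{enumerate}[\upshape(i)]
\item A $P$-invariant formal power series, or meromorphic germ at the origin, depends only on $\xi\eta$.
\item Let $F$ be a $P$-invariant $C^\infty$ function, and let $\hat f(\xi\eta)$ be its Taylor series at the origin. Then the Taylor series of $F$ at every point of the two axes is also $\hat f(\xi\eta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) A series in $\xi,\eta$, possibly divided by a monomial, can be written as $\sum_{n\in\Z}F_n(\xi\eta)\,\xi^n$. Invariance gives $(\Lambda^n-1)F_n=0$, so $F_n=0$ for $n\neq0$.

It remains to see that the complexification of an invariant meromorphic germ has poles only on the axes. The branches of its polar curve are permuted by $P$, so each is invariant under some iterate $P^n$ with $n\geq1$. A branch other than an axis has a Puiseux expansion $\eta=c\,\xi^a+\dots$ with $c\neq0$ and $a>0$. Under $P^n$ the coefficient $c$ is multiplied by $\Lambda(0,\eps)^{-n(1+a)}$, whose modulus is less than one. So such a branch cannot be invariant.

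(ii) Let $f_N$ be the truncation of $\hat f$ at degree $N$. The function $R=F-f_N(\xi\eta)$ is invariant and is $O\big((|\xi|+|\eta|)^{2N+2}\big)$. Take a point $(\xi,\eta)$ with $\eta\neq0$ near a point $(\xi_0,0)$ of the unstable axis. Iterate it backwards until its first coordinate becomes smaller than $|\eta|^{1/2}$ in modulus. The product of the coordinates is preserved, so at that moment both are $O(|\eta|^{1/2})$. Hence $R(\xi,\eta)=O(|\eta|^{N+1})$ near $(\xi_0,0)$. Since $N$ is arbitrary, the claim follows on this axis. The other axis is treated with forward iterates.
\end{proof}

The function $\xi\eta$ is invariant under $P_\eps$. It therefore extends along the flow to an analytic first integral of $X_\eps$ near $\Pi$. For $\eps=0$, Proposition \ref{prop:local} gives $L=f(\xi\eta)$ with $f$ analytic, and $f'(0)\neq0$ because $O$ is a non-degenerate critical point of $L$.

We define $J_\eps=f(\xi\eta)$, with this same $f$ for all $\eps$. There is a disc $U\subset\Sigma$ around $O$ such that $J_\eps$ is a first integral of $X_\eps$ on $U\times S^1$, jointly analytic in the point and in small $\eps$. By construction $J_0=L$.

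Let $z_\pm\in\Sigma$ be the points of the two homoclinic loops with $\varphi=0$. Choose $t_0>0$ so that the reduced orbits of $z_\pm$ lie in $U$ at all times $|t|\geq t_0$. Choose small discs $U_\pm\subset\Sigma$ around $z_\pm$ on which $dL\neq0$, and put $W_\pm=U_\pm\times S^1$. If these discs and $\eps$ are small enough, the functions
\[ J^u_\eps=J_\eps\circ\Phi_\eps^{-t_0},\qquad J^s_\eps=J_\eps\circ\Phi_\eps^{t_0} \]
are defined and analytic on $W_+$ and $W_-$. These are the functions in (\ref{eq:dep}).

\subsection{Proof of the Main Lemma}

Suppose first that $F$ is a non-constant meromorphic first integral of $X_\eps$. In a flow box it depends only on the transverse variables, so it restricts to a $P_\eps$-invariant meromorphic function on the section. By Proposition \ref{prop:local}(i), $dF\wedge dJ_\eps=0$ near $\Pi_\eps$, and hence on the connected set $U\times S^1$. Since $F$ is invariant under the flow,
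\[ dF\wedge dJ^u_\eps=dF\wedge dJ^s_\eps=0\quad\text{on }W_\pm . \]
As $M$ is connected, $dF$ does not vanish identically on any open set. This proves (\ref{eq:dep}).

Suppose now that $F$ is a $C^\infty$ first integral which is not flat along $\Pi_\eps$. We first recall Poincar\'e's argument showing that each of $W_\pm$ contains a homoclinic point. On the section $W_\pm\cap\{\varphi=0\}$ we may use the coordinates $(\theta,L_\eps)$. The unstable and the stable manifold of $\Pi_\eps$ cut it in two closed curves near $\{z_\pm\}\times S^1$, and these are graphs over the $\theta$-circle. The symplectic form vanishes on both manifolds. By Stokes' theorem, the integral of the Liouville form over each curve equals its integral over $\Pi_\eps$. On the section the Liouville form is $L_\eps\,d\theta$. So the two graphs have the same mean value, and they meet at some point $z$.

By Proposition \ref{prop:local} there is a non-constant formal series $\tilde f$ such that the Taylor series of $F$ is $\tilde f(J_\eps-j_*)$ at all points of the local stable and unstable manifolds. Transport this by the flow. At $z$, the Taylor series of $F$ equals both $\tilde f(J^u_\eps-j_*)$ and $\tilde f(J^s_\eps-j_*)$. Differentiating,
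\[ \tilde f'(J^u_\eps-j_*)\,dJ^u_\eps=\tilde f'(J^s_\eps-j_*)\,dJ^s_\eps . \]
The two scalar factors are non-zero formal series. Hence the analytic form $dJ^u_\eps\wedge dJ^s_\eps$ has zero Taylor series at $z$, and so it vanishes on the connected set $W_\pm$. \qed

\section{Proof of the Key Lemma}

\subsection{The first variation}

Since $J_0=L_0$, we can write $J_\eps=L_\eps+\eps K_\eps$, where $K_\eps$ is analytic on $U\times S^1$ and in $\eps$. By (\ref{eq:Ldot}), the function $K=K_0$ satisfies
\[ X_0K=\partial_\theta V . \]
Fix $m\geq1$ and write the $m$th Fourier term of $K$ in $\theta$ as $im\,k(\varphi,u)\,e^{im\theta}$. The function $k$ is analytic on $U$. Since $X_0$ commutes with $\partial_\theta$,
\begin{equation}\label{eq:cohom}
X_0\big(k\,e^{im\theta}\big)=v_m\,e^{im\theta}\quad\text{on }U\times S^1 .
\end{equation}

\begin{proposition}\label{prop:firstvar}
Under the hypothesis of the Key Lemma, on $W_+$ and on $W_-$ we have
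\begin{equation}\label{eq:match}
\big(k\,e^{im\theta}\big)\circ\Phi_0^{t_0}-\big(k\,e^{im\theta}\big)\circ\Phi_0^{-t_0}=\int_{-t_0}^{t_0}\big(v_m\,e^{im\theta}\big)\circ\Phi_0^t\,dt .
\end{equation}
\end{proposition}

\begin{proof}
By (\ref{eq:Ldot}), $J^s_\eps-J^u_\eps=\eps\Delta+O(\eps^2)$, where
\[ \Delta=K\circ\Phi_0^{t_0}-K\circ\Phi_0^{-t_0}-\int_{-t_0}^{t_0}(\partial_\theta V)\circ\Phi_0^t\,dt . \]
Also $J^u_0=L$. Therefore
\[ dJ^u_\eps\wedge dJ^s_\eps=\eps\,dL\wedge d\Delta+O(\eps^2), \]
and the hypothesis gives $dL\wedge d\Delta=0$. Contract this form with $\partial_\theta$. Since $\partial_\theta L=0$ and $dL\neq0$, we get $\partial_\theta\Delta=0$. The vanishing of the $m$th Fourier term of $\Delta$ is (\ref{eq:match}).
\end{proof}

\subsection{Passing to the commutator}

The function $k$ extends holomorphically to a neighbourhood of $O$ in $\C^2$, where (\ref{eq:cohom}) continues to hold. Let $j<j_*$ be close to $j_*$, and let $\mu=j^2$. By (\ref{eq:forms}) and (\ref{eq:cohom}), the function $G=jk$ solves (\ref{eq:lin}) on the part of $\mathcal C_\mu$ near $O$.

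As $j\to j_*$ the path $\ell$ shrinks to $O$. So for $j$ close enough, $G$ is a solution along all of $\ell$.

Next consider the real circle $\gamma_\pm$. It consists of two arcs. One is traversed during the time $[-t_0,t_0]$ by the orbit of its point with $\varphi=0$, a point which lies in $U_\pm$. The other contains the base point, and it lies in $U$ when $j$ is close to $j_*$. On the second arc $G$ is a solution of (\ref{eq:lin}). Equation (\ref{eq:match}) says that its continuation along the first arc arrives at the value of $G$ at the other end.

Thus $G$ returns to its initial value along $\gamma_+$ and along $\ell\gamma_-\ell^{-1}$, hence along their commutator. So does $e^{im\theta}$, because the integral of $d\theta$ along a commutator is zero. Since $\omega_m=d(e^{im\theta}G)$, we conclude that $\Per_m(\mu)=0$.

This holds for all real $\mu<I_*$ close to $I_*$. By analytic continuation, $\Per_m\equiv0$ on $\mathcal D$. \qed

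\section{Proof of the Non-vanishing Lemma}

Throughout this section we write $v=v_m$, $d=d_m$ and $\omega=\omega_m$. We suppose that $\Per_m\equiv0$ and derive a contradiction.

\subsection{The leaf for large values of $I$}

Far out in the half-strip $S$ we have $|e^{i\varphi}|\gg1$. The relation $I=A+B+C(e^{i\varphi}+e^{-i\varphi})$ then determines $e^{i\varphi}=I/C+O(1)$ as a holomorphic function of $I$ on $\{|I|\geq\rho\}$, for some large $\rho$. Consequently
\begin{equation}\label{eq:v}
i\,d\varphi=\big(I^{-1}+O(I^{-2})\big)\,dI,\qquad v=c\,I^d\big(1+O(I^{-1})\big),\qquad c\neq0 .
\end{equation}
We have $D=C^2\sin^2\varphi+(AB-C^2)$, and both $\sqrt D$ and $\sin\varphi$ are positive on the line $\Re\varphi=\pi/2$. Also $C\sin\varphi\,d\varphi=-\frac12dI$. Therefore, after increasing $\rho$,
\begin{equation}\label{eq:r}
\sqrt D\,d\varphi=-\tfrac12\big(1+r(I)\big)\,dI,\qquad 1+r=\Big(1+\frac{AB-C^2}{C^2\sin^2\varphi}\Big)^{1/2}.
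\end{equation}
The function $r$ is holomorphic on $\{|I|\geq\rho\}$ and is $O(I^{-2})$. It is not identically zero, because $AB\neq C^2$.

For large $|\mu|$, the variable $y$ is a global coordinate on the corresponding part of $\mathcal C_\mu$. This part is
\[ \Omega_\mu=\{y\in\C:\ |\mu(1+y^2)|\geq\rho\}, \]
the plane with two small discs around $\pm i$ removed.

\begin{proposition}\label{prop:outer}
On $\Omega_\mu$ we have
\begin{equation}\label{eq:dh}
i\,d\theta=-\frac{dy}{y-i}+dh,\qquad dh=\Big(\alpha(I)+\frac{\beta(I)}{y}\Big)\,dI,
\end{equation}
where $\alpha,\beta$ are holomorphic on $\{|I|\geq\rho\}$, independent of $\mu$, and $O(I^{-2})$. Moreover $\beta\not\equiv0$. If $\theta$ is normalized so that $e^{i\theta}=e^h/(y-i)$, then
\begin{equation}\label{eq:omega}
\omega=-c\,\mu^{d+1}\,e^{mh}\,\big(1+O(I^{-1})\big)\,\zeta(y)\,dy,
\end{equation}
with $\zeta$ as in Lemma \textnormal{\ref{lem:euler}}.
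\end{proposition}

\begin{proof}
Note that $B+C\cos\varphi=\frac12(I+B-A)$. Substituting (\ref{eq:v}) and (\ref{eq:r}) in (\ref{eq:forms}), we get
\[ i\,d\theta=-\frac12\Big(1+\frac iy\Big)\frac{dI}{I}+\Big(\alpha+\frac\beta y\Big)dI,\qquad \alpha=O(I^{-2}),\quad\beta=-\frac{i\,r}{2I}. \]
Since $dI/I=2y\,dy/(1+y^2)$, the first term equals $-dy/(y-i)$. Next, $dI=2\mu y\,dy$ gives
\[ \omega=-\mu\,e^{im\theta}\,v\,(1+r)\,dy . \]
Finally, $(y-i)^{-m}I^d=\mu^d\zeta(y)$, and (\ref{eq:omega}) follows.
\end{proof}

\subsection{Removing the real loops}

Put $I_1=I_*+i\rho$, and for large $|\mu|$ put $y_1=-i\sqrt{1-I_1/\mu}$. Take $\mu=I_*+iR$ with $R$ large. Along $\ell$, the value of $I$ goes vertically from $I_*$ up to $\mu$ and back, passing twice through $I_1$. Let $\ell_0\subset\Omega_\mu$ be the part of $\ell$ between these two passages. It is the segment from $y_1$ to $-y_1$.

\begin{proposition}\label{prop:inner}
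There are functions $b_\pm(\mu)$, holomorphic in a neighbourhood of $\mu=\infty$ in the Riemann sphere, with the following property. For $\mu=I_*+iR$ and $R$ large, the solution of \textnormal{(\ref{eq:lin})} with value $b_+$ at $y_1$, continued along $\ell_0$, has value $b_-$ at $-y_1$.
\end{proposition}

\begin{proof}
For large $\mu$ in the upper half-plane, $y=\mp i\sqrt{1-I/\mu}$ along $\gamma_\pm$. The same formulas hold along the initial and the final piece of $\ell$, respectively. These four paths have fixed projections to the $\varphi$-plane when $\mu=I_*+iR$, and along them the forms (\ref{eq:forms}) are holomorphic in $1/\mu$.

In particular $\tau_\pm$ and $\int_{\gamma_\pm}\omega$ are holomorphic at $\mu=\infty$. There $1/y=\pm i$, so
\[ |\tau_\pm(\infty)|=\exp\Big(\mp m\int_0^{2\pi}\frac{\sqrt D}{I}\,d\varphi\Big)\neq1 . \]
Hence the functions
\[ G_\pm=\frac1{\tau_\pm-1}\int_{\gamma_\pm}\omega \]
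are holomorphic at $\mu=\infty$. By (\ref{eq:split}), the equation $\Per_m=0$ is equivalent to
\[ \int_\ell\omega=\tau_\ell\,G_--G_+ . \]
This says that the solution of (\ref{eq:lin}) with initial value $G_+$, continued along $\ell$, has final value $G_-$. Let $b_+$ be obtained by continuing $G_+$ along the initial piece of $\ell$. Let $b_-$ be obtained by continuing $G_-$ backwards along the final piece. Both are holomorphic at $\mu=\infty$.
\end{proof}

\subsection{The case $d\geq m$}

Let $\mu=I_*+iR$ with $R\to\infty$. Normalize $h=0$ at $y=0$, and $e^{i\theta}=e^h/(y-i)$. On $\ell_0$ we have $|y|\leq1$. We claim that $h$ is bounded on $\ell_0$, uniformly in $R$, and that $h(xy_1)\to0$ for each fixed $x\in(-1,1)$.

Since $dI=2\mu y\,dy$, formula (\ref{eq:dh}) gives
\[ |dh|\leq\text{const}\cdot|\mu|\,|I|^{-2}\,|dy| . \]
So for any fixed $\kappa>0$, the variation of $h$ on the part of $\ell_0$ where $|I|\geq\kappa|\mu|$ is $O(1/|\mu|)$. This proves the second claim. Where $|I|\leq|\mu|/2$ we have $|y|^2\geq1/2$, and therefore $|dh|\leq\text{const}\cdot|I|^{-2}|dI|$. The last form is integrable along the vertical ray from $I_1$. This proves the first claim.

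As $d\geq m$, the function $\zeta$ is a polynomial. Also $y_1\to-i$. By (\ref{eq:omega}) and dominated convergence,
\[ \mu^{-d-1}\int_{\ell_0}\omega\ \longrightarrow\ -c\int_{-i}^{i}\zeta\,dy, \]
and the limit is not zero by Lemma \ref{lem:euler}(i).

On the other hand, Proposition \ref{prop:inner} gives
\[ \int_{\ell_0}\omega=b_-\,e^{im\theta}\big|_{-y_1}-b_+\,e^{im\theta}\big|_{y_1}. \]
The functions $b_\pm$ and $h$ are bounded. We have $|y_1-i|\to2$, while $|y_1+i|=|I_1/\mu|/|y_1-i|$ is of order $1/|\mu|$. So the right-hand side is $O(|\mu|^m)$. Since $d+1>m$, this is a contradiction.

\subsection{The case $m/2\leq d<m$}

Let $c_+$ and $c_-$ be the loops in $\Omega_\mu$, based at $y_1$ and $-y_1$, which lie over the positively oriented circle $|I|=|I_1|$. They surround $-i$ and $i$ respectively. Let $\mathcal A_\pm$ be the affine maps given by continuation of the solutions of (\ref{eq:lin}) along $c_\pm$. Their linear parts are
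\[ \sigma_\pm=\exp\Big(-im\oint_{c_\pm}d\theta\Big). \]

\begin{proposition}\label{prop:sigma}
We have $\sigma_+\sigma_-=1$, and $\sigma_+$ is a non-constant holomorphic function of $\mu$ near $\infty$.
\end{proposition}

\begin{proof}
In (\ref{eq:dh}), the periods of $dy/(y-i)$ lie in $2\pi i\Z$, and $\oint\alpha\,dI=0$. On $c_\pm$ we have $1/y=\pm i(1-I/\mu)^{-1/2}$. Therefore
\[ \sigma_\pm=\exp\Big(\mp im\oint_{|I|=|I_1|}\beta(I)\,(1-I/\mu)^{-1/2}\,dI\Big). \]
Write $\beta=\sum_{n\geq2}\beta_nI^{-n}$ and $(1-x)^{-1/2}=\sum_{n\geq0}a_nx^n$, where every $a_n$ is positive. The integral equals $2\pi i\sum_{n\geq1}a_n\beta_{n+1}\mu^{-n}$. It is not constant, because $\beta\not\equiv0$.
\end{proof}

The identity in Proposition \ref{prop:inner} can be continued analytically as $\mu$ moves in a neighbourhood of infinity, provided we deform $\ell_0$ continuously. In the $I$-plane, $\ell_0$ goes from $I_1$ to the branch point $\mu$ and returns by the same route on the other sheet. When $\mu$ makes $n$ positive turns around the origin, this route acquires $n$ turns around the circle $|I|=|I_1|$. Thus $\ell_0$ is deformed into $c_+^n\,\ell_0\,c_-^{-n}$, while $y_1$ and $b_\pm$ return to their values.

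Let $\mathcal T$ be the affine map given by continuation along $\ell_0$. We have shown that
\begin{equation}\label{eq:alln}
\mathcal T\big(\mathcal A_+^n\,b_+\big)=\mathcal A_-^n\,b_-\qquad\text{for all }n\in\Z .
\end{equation}
By Proposition \ref{prop:sigma}, for all large $\mu=I_*+iR$ the three numbers $1$, $\sigma_+$ and $\sigma_-=\sigma_+^{-1}$ are distinct. As sequences in $n$, the two sides of (\ref{eq:alln}) have the forms $p+q\sigma_+^n$ and $p'+q'\sigma_-^n$. Their equality forces $q=q'=0$. Hence $\mathcal A_+b_+=b_+$ and $\mathcal A_-b_-=b_-$.

The loops $c_+$ and $\ell_0c_-\ell_0^{-1}$ generate the fundamental group of $\Omega_\mu$. So the solution $G$ with value $b_+$ at $y_1$ is single-valued on $\Omega_\mu$. The circle $|y|=2$ is homologous to $c_++c_-$ and $\sigma_+\sigma_-=1$, so $e^{im\theta}$ is single-valued on that circle too. It follows that
\[ \oint_{|y|=2}\omega=\oint_{|y|=2}d\big(e^{im\theta}G\big)=0 . \]

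On this circle $|I|\geq3|\mu|$. Normalizing $h=0$ at $y=2$, we get from (\ref{eq:dh}) that $h=O(1/|\mu|)$ there. By (\ref{eq:omega}),
\[ \mu^{-d-1}\oint_{|y|=2}\omega\ \longrightarrow\ -c\oint_{|y|=2}\zeta\,dy . \]
The limit is not zero by Lemma \ref{lem:euler}(ii). This contradiction proves the Non-vanishing Lemma, and with it Theorem \ref{thm:main}. \qed

\end{document}
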